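\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Orb}{\mathrm{O}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{N}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\scr}{\mathscr}
\newcommand{\wt}{\widetilde}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{void}[subsubsection]{}
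\numberwithin{equation}{section}

\title{Galois representations for the metaplectic double cover of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a CM field $F$ and an odd prime $p$ unramified in $F$, we attach a Galois representation to every Hecke eigenclass in the genuine mod $p$ cohomology of the metaplectic double cover of $\GL_n$ over $F$. These classes belong to noncongruence arithmetic groups and are not assumed to lift to characteristic zero. We also attach Galois representations to mod $p$ coherent cohomology classes of half-integral weight on the Shimura varieties of $\U(n,n)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

This article proves a reciprocity law for covering groups over number fields. The L-group of a cover was defined by Weissman \cite{Wei}, and by Zhao \cite{Zha} for the \'etale metaplectic covers which originate in \cite{Del}. It ought to receive Galois representations attached to genuine Hecke eigenclasses, including torsion classes. We construct these representations mod $p$ for the double cover of $\GL_n$ over a CM field.

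Two existing results border on ours:
\begin{enumerate}
\item Flicker \cite{Fli} and Flicker--Kazhdan \cite{FK} lift genuine cusp forms on covers of $\GL_n$ to $\GL_n$, under local hypotheses if $n>2$. One may then apply \cite{HLTT} to cohomological lifts.
\item Scholze \cite{Sch15} attaches Galois representations to torsion classes of \emph{congruence} subgroups of $\GL_n$.
\end{enumerate}
Neither method reaches genuine torsion classes. The trace formula does not see them, and Scholze's argument passes through the singular cohomology of a Shimura variety, which has no genuine counterpart because the relevant cover is nonsplit at the real places. To my knowledge, the theorem below is new even for Bianchi groups.

\subsection{Genuine cohomology}

\begin{void}
Let $F$ be a CM field with maximal totally real subfield $F^+$. Let $n\ge2$, let $p$ be an odd prime, and put $k:=\overline{\mathbb F}_p$. Let $\wt\GL_n$ be the pullback of the metaplectic double cover of $\SL_{n+1}$ along $g\mapsto\diag(g,\det g^{-1})$. This is a Kazhdan--Patterson cover \cite{KP}.

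Since $F$ has no real place, $\GL_n(F)$ lifts to $\wt\GL_n(\mathbb A_{F,f})$. For a compact open subgroup $K\subset\GL_n(\mathbb A_{F,f})$ equipped with a splitting, we set:
$$
H^*_{\rm gen}(K):=H^*\bigl(\GL_n(F),\scr C(\wt\GL_n(\mathbb A_{F,f})/K)\bigr),
$$
where $\scr C$ denotes genuine $k$-valued functions, cf.~\cite{HL}. No condition is imposed on $K$ at $p$.

For almost all places $w$ of $F$, this space carries Hecke operators $T_{w,1},\dots,T_{w,n}$. The operator $T_{w,i}$ lies over the double coset of $\diag(\varpi_w^2,\dots,\varpi_w^2,1,\dots,1)$, with $i$ nontrivial entries, see \S\ref{satake}. Write $q_w$ for the norm of $w$ and $\Frob_w$ for a geometric Frobenius element.
\end{void}

\begin{thmx}\label{A}
Suppose that $p$ is unramified in $F$. Let $(a_{w,i})$ be the system of eigenvalues of a Hecke eigenclass in $H^*_{\rm gen}(K)$, and put $a_{w,0}:=1$. Then there is a continuous semisimple representation $\rho:\Gal(\bar F/F)\to\GL_n(k)$ such that for all but finitely many places $w$ split over $F^+$, $\rho$ is unramified at $w$ and:
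$$
\det(X-\rho(\Frob_w))=\sum_{i=0}^n(-1)^iq_w^{-i(n-i)}a_{w,i}X^{n-i}.
$$
\end{thmx}

The roots of this polynomial form the metaplectic Satake parameter at $w$. Since the places in question have density one, they determine $\rho$.

\begin{void}\emph{Noncongruence subgroups.}
Concretely, $H^*_{\rm gen}(K)$ is a sum of cohomology groups of congruence subgroups with coefficients in Kubota characters, whose kernels are not congruence subgroups. If $n\ge3$ and $\pm1$ are the only roots of unity in $F$, every subgroup of finite index in $\SL_n(\scr O_F)$ contains the kernel of a Kubota character on a congruence subgroup \cite{BMS}. Theorem \ref{A} thus treats exactly the part of the tower of arithmetic subgroups which \cite{Sch15} leaves out.

We do not treat ramified primes $p$, covers of higher degree, or coefficients $\mathbb Z/p^r$ for $r>1$.
\end{void}

\subsection{Half-integral weight}

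\begin{void}
Let $X$ be the special fiber at $p$ of a toroidal compactification of the Shimura variety of $\U(n,n)$, of sufficiently small level prime to $p$. In \S\ref{sec-shimura}, we construct a line bundle $\scr L$ of weight $\frac12$ on $X$, on which the double cover acts genuinely.
\end{void}

\begin{thmx}\label{B}
Suppose that $p$ is unramified in $F$. For any automorphic vector bundle $\scr V$, every Hecke eigensystem in $H^*(X,\scr V\otimes\scr L)$ is attached to a representation $\Gal(\bar F/F)\to\GL_{2n}(k)$, in the sense of \S\ref{satake}.
\end{thmx}

\begin{void}\emph{From $\GL_n$ to $\U(n,n)$.}
Freitag \cite{Fre} observed that Hermitian multiplier systems of weight $\frac12$ restrict to Kubota characters on the Siegel Levi subgroup. Accordingly, we find $H^*_{\rm gen}(K)$ in the coherent cohomology of the boundary of $X$ (\S\ref{sec-boundary}). For linear groups, this variant of \cite{HLTT} was announced by Boxer \cite[\S1.3]{Box}.

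The Hasse invariants of Boxer and Goldring--Koskivirta \cite{GK} then move any eigensystem to the supersingular points, as in Serre's letter \cite{Ser}. There it becomes an eigensystem of a definite unitary group $I$.
\end{void}

\begin{void}\emph{The definite group.}
It remains to prove a Shimura correspondence for $I$ (\S\S\ref{sec-transfer}--\ref{sec-definite}). The orbit map $\delta\mapsto\delta^2$ and the use of the topological Jordan decomposition follow \cite{FK}. We supply a transfer factor for unitary groups and reduce its properties to ordinary endoscopy.

There is a further difficulty: the geometry provides a cover of $I$ only away from $p$, and a splitting only over elements close to $1$ at $p$. We recover the missing structure from the connected components of Rapoport--Zink spaces. Endoscopic terms are removed by a congruence at $p$, using an idea of Scholze \cite[\S7]{Sch18} in the form given to it by Beuzart-Plessis \cite[Appendix D]{FS}.
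\end{void}

\section{Double covers}

This section collects the facts about double covers which enter our calculations.

\begin{void}
From now on, $p$ is unramified in $F$. Write $F=F^+(\sqrt D)$ and let $\eta$ be the quadratic character of $F/F^+$. Fix a unitary Hecke character $\mu$ of $F$ extending $\eta$, and an isomorphism $\mathbb C\cong\overline{\mathbb Q}_p$. Places of $F^+$ are denoted by $v$. The quadratic Hilbert symbol of an \'etale algebra $E$ over a local field is denoted by $(\,,)_E$.

Put $m:=2n$. Let $G$ be the unitary group of the split Hermitian space $F^m$. Write $G_v:=G(F_v^+)$, and $G^p$ for its group of finite ad\`elic points away from $p$.

The letter $S$ stands for a finite set of primes containing $2$, $p$, the primes at which $F$ or $\mu$ ramifies or $D$ is not a unit, and all primes below a bound depending on $n$, so that (E3) and \S\ref{galois-input} below apply outside $S$. A place $w$ of $F$ is \emph{good} if it is split over $F^+$ and prime to $S$.
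\end{void}

\subsection{Commutators and involutions}

\begin{void}
A simply connected absolutely simple group has a unique nontrivial $\{\pm1\}$-valued \'etale metaplectic cover \cite[Proposition 5.1.11]{Zha}. It defines local and ad\`elic double covers, the latter split over rational points \cite{Del}, \cite[\S\S2.1--2.2]{Zha}. The \emph{standard cover} of a unitary group $\U(V)$ is the pullback of this cover along:
$$
\U(V)\to\SU(V\oplus\langle1\rangle),\quad g\mapsto(g,\det g^{-1}),
$$
and likewise for $\GL_r$. We write $\tilde g$ for a lift of $g$. The element $\tilde g^2$ does not depend on the lift.

A \emph{level} is a compact open subgroup $K\subset G^p$ equipped with a splitting, which outside $S$ is the standard hyperspecial subgroup with its canonical splitting. Any two splittings agree after shrinking $K$ at $S$.
\end{void}

\begin{void}
The symmetric form of the standard cover is $b(x,y)=\sum x_iy_i+\sum x_i\sum y_i$. If $x,y$ are local points of a torus $T$, with Kummer classes $\partial x,\partial y\in H^1(F_v^+,T[2])$, then the commutator of their lifts is given by \cite[Corollary 4.7.6]{Zha}:
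\begin{equation}\label{comm}
[x,y]=b(\partial x\cup\partial y)\in H^2(F_v^+,\mu_2)=\{\pm1\}.
\end{equation}
Suppose that $T=\Res_{E/F_v^+}\mathbb G_m$ and that its basic cocharacters map to vectors $\pm e_i$ with distinct indices $i$. Then \eqref{comm} reads:
\begin{equation}\label{comm2}
[x,y]=(x,y)_E\cdot(\Nm x,\Nm y)_{F_v^+}.
\end{equation}

By an \emph{involution} we mean an element $s$ with $s^2=1$. Its eigenspaces are denoted by $V_\pm(s)$.
\end{void}

\begin{lem}\label{invol}
Let $V$ be a Hermitian space over $F_v$, for a finite nonsplit place $v$. For an involution $s\in\U(V)$, we have $\tilde s^2=c\cdot\eta(\disc V_-(s))$, where $c$ depends only on $\dim V_-(s)$.
\end{lem}
\begin{proof}
The $(-1)$-eigenspace of $(s,\det s)$ is an orthogonal sum of planes $P$. By \eqref{comm}, the lifts of the elements $-1\in\SU(P)$ commute. It thus suffices to show that $(\wt{-1})^2=(-1,-1)_v\,\eta(-\disc P)$ in the cover of $\SU(P)$.

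If $P$ is isotropic, this is a Steinberg relation in $\SL_2$. Otherwise, $\SU(P)$ is the localization at $v$ of $\SL_1(B)$, for a quaternion algebra $B$ over $F^+$ ramified exactly at $v$ and at one real place. At that real place the cover splits, so $(\wt{-1})^2=1=-(-1,-1)_{\mathbb R}$. The product of $(\wt{-1})^2$ over all places is $1$, and we conclude by Hilbert reciprocity.
\end{proof}

\subsection{Hecke algebras}

\begin{void}\label{satake}
Consider the standard cover of $\GL_r(F_w)$, for $w\nmid2$. By \eqref{comm2}, the commutator on the diagonal torus is $\prod_{i\ne j}(x_i,y_j)$. Hence:
$$
t\mapsto t^*:=\tilde t^2\prod_{i<j}(t_i,t_j)
$$
is a Weyl-equivariant homomorphism into the center of the cover of this torus. It sends the value at $a$ of a coroot to Steinberg's element $h(a^2)$. We define $T_{w,i}$ by the double coset of $\diag(\varpi,\dots,\varpi,1,\dots,1)^*$, with $i$ entries $\varpi$.

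The \emph{Satake parameter} of a normalized genuine unramified principal series is the multiset $\alpha$ of values of its inducing character on the elements $e_j(\varpi)^*$. The Satake isomorphism \cite{McN} is triangular, with image the Weyl invariants supported on the kernel of $b$ mod $2$. This kernel is $2\mathbb Z^r$ for even $r$ and $2\mathbb Z^r+\mathbb Z(1,\dots,1)$ for odd $r$. It contains no dominant element strictly below $(2,\dots,2,0,\dots,0)$. Thus $T_{w,i}$ acts by $q_w^{i(r-i)}$ times the $i$th elementary symmetric function of $\alpha$.

We use the same formula to define the Satake parameters $\alpha(w)$ of a $k$-valued eigensystem. An eigensystem of $\GL_n$ or $G$ will always refer to the good places. It is \emph{attached} to a continuous semisimple representation of $\Gal(\bar F/F)$ if, at every good $w$, the latter is unramified and $\Frob_w$ has eigenvalues $\alpha(w)$.
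\end{void}

\begin{void}\label{iwahori}
Take $r=m$ and let $\Iw$ be the standard Iwahori subgroup. For dominant $t=\lambda(\varpi)$, put:
$$
\Theta_t:=q_w^{-\langle\rho,\lambda\rangle}[\Iw\,t\,\Iw],\qquad\wt\Theta_t:=q_w^{-\langle\rho,2\lambda\rangle}[\Iw\,t^*\,\Iw],
$$
where $\rho$ is the half sum of positive roots. By the Bernstein presentation \cite{Sav}, \cite{GGK}, the linear and genuine Iwahori--Hecke algebras over $\mathbb C$ are isomorphic via $\Theta_t\mapsto\wt\Theta_t$ and the identity on the finite Hecke algebra. This isomorphism preserves spherical modules and their Satake parameters.

The traces of the $\Theta_t$, for strictly dominant $t$, determine the weights of a finite-dimensional module. These in turn determine its irreducible constituents \cite[\S6]{Zel}.
\end{void}

\section{Transfer}\label{sec-transfer}

In this section, we compare orbital integrals at $\tilde\delta^2$ with orbital integrals at $\delta$. We always assume that $\delta^2$ is regular semisimple. We write $|\delta|_G:=|\det(1-\mathrm{Ad}\,\delta\mid\mathfrak g/\mathfrak t)|^{1/2}$, and similarly on Lie algebras.

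\subsection{The transfer factor}

\begin{void}
For an \'etale $F_v^+$-algebra $L$ and $z\in(L\otimes_{F^+}F)^\times$, with trace and norm $\Tr z,\Nm z\in L$, we put:
$$
\varepsilon_L(z):=(\Tr z,-D\Nm z)_L\cdot\mu_v(\Nm_{L\otimes F/F_v}z).
$$
The symbol is taken to be $1$ on factors where $\Tr z=0$. Near such $z$, the element $-D\Nm z$ is a square, so $\varepsilon_L$ is locally constant. The same remark, applied modulo the maximal ideal, gives $\varepsilon_L(z)=1$ if $v$ is prime to $S$ and $z$ is a unit. Since $\mu$ extends $\eta$, we have:
\begin{equation}\label{scale}
\varepsilon_L(az)=(a,-\Nm z)_L\,\varepsilon_L(z),\quad a\in L^\times.
\end{equation}
\end{void}

\begin{void}
Let $\delta$ belong to $G_v$ or to an inner form, and write $F_v[\delta]=E^+\otimes F$. The $m$ homomorphisms $E^+\to\bar F_v^+$ send $\delta$ to elements $\delta_1,\dots,\delta_m$ of $\bar F_v^+\otimes F$. Let $L$ be the \'etale algebra defined by the Galois set of unordered pairs of these homomorphisms. The sums $\delta_i+\delta_j$ define an element $z\in(L\otimes F)^\times$, and we set:
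$$
\Delta_v(\delta):=\varepsilon_L(z).
$$
This is a stable invariant. For rational $\delta$, Hilbert reciprocity gives $\prod_v\Delta_v(\delta)=1$.

Given a regular element $x$ of the Lie algebra and an involution $s$ commuting with it, we put $R(x,s):=\prod\bigl((x_i-x_j)/\sqrt D\bigr)\in F_v^+$. Here $x_i$ and $x_j$ run over the eigenvalues of $x$ on $V_+(s)$ and $V_-(s)$ respectively.
\end{void}

\begin{lem}\label{factor}
The following statements hold:
\begin{enumerate}
\item on a compact real unitary group, $\Delta_v(\delta)|\delta^2|_G/|\delta|_G$ is a symmetric Laurent polynomial in the eigenvalues of $\delta$;
\item if $w\mid v$ is good and $\delta\in\GL_m(F_w)$ is diagonal with entries of distinct valuations, then $\Delta_v(\delta)=\mu_w(\det\delta)^{m-1}\prod_{i<j}(\delta_i,\delta_j)$;
\item if $v$ is finite and the eigenvalues of $x$ are sufficiently small, then $\Delta_v(s\exp(x/2))=c\cdot\eta(R(x,s))$, where $c$ depends only on $\dim V_-(s)$;
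\item if $v$ is prime to $S$ and the eigenvalues of $\delta$ are units, then $\Delta_v(\delta)=\prod(-1)^{\val_{L'}(z)}$, the product being taken over the fields $L'$ in $L$ over which the corresponding roots $\pm\beta$ are Galois conjugate.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The symbol is trivial, as $-D\Nm z>0$. We have $\mu_v(z)=(z/|z|)^{2a+1}$ for an integer $a$, so the function is $\prod_{i<j}(\delta_i+\delta_j)(\delta_i\delta_j)^a$.

(2) The components of $z$ are $z_1=\delta_i+\delta_j$ and $z_2=\delta_i^{-1}+\delta_j^{-1}$. We have $(z_1+z_2,-z_1z_2)=(z_1,z_2)=(\delta_i,\delta_j)$ and $\mu_w(z_1/z_2)=\mu_w(\delta_i\delta_j)$.

(3) On pairs within one eigenspace of $s$, $z$ is close to $\pm2$. On mixed pairs, $z=az_0$ with $a=(x_i-x_j)/\sqrt D$ in $L$ and $z_0$ close to $\sqrt D/2$. The value of $\varepsilon_L$ on an element of $F_v$ depends only on the degree of $L$. We conclude by \eqref{scale} and $(a,D)_L=\eta(\Nm_{L/F_v^+}a)$. The bound on $x$ is uniform, as only finitely many algebras $L$ occur.

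(4) Only factors $L'$ on which $z$ is not a unit contribute. By \eqref{scale}, each contributes $(\varpi_{L'},-\Nm z)^{\val_{L'}(z)}$, and $\Nm z$ has even valuation. We have $\Nm z=\beta(\delta)+\beta(\delta)^{-1}+2$, hence:
$$
(\beta(\delta)-\beta(\delta)^{-1})^2=\Nm z\,(\Nm z-4).
$$
Thus $-\Nm z$ is a square in $L'$ if and only if $\beta$ is defined over $L'$.
\end{proof}

\subsection{Matching functions}

\begin{void}
Let $v$ be finite. Let $x$ be a regular semisimple element of a unitary group or of its Lie algebra, and let $e$ be an involution commuting with $x$. Each stable conjugate $x'$ comes with an involution $e'$. We put:
$$
\kappa_e(x'):=\eta\bigl(\disc V_-(e')/\disc V_-(e)\bigr),\qquad\Orb^e(x,\phi):=\sum_{x'}\kappa_e(x')\Orb(x',\phi),
$$
with $\kappa_e:=1$ if $v$ is split. In particular, $\SO:=\Orb^1$ is the stable orbital integral. We shall use three results of ordinary endoscopy.
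\begin{enumerate}
\item[(E1)] For $\phi\in C_c^\infty(\mathfrak g_v)$ and $a+b=m$, there is a test function $\phi^H$ on the Lie algebra of the quasi-split group $H=\U_a\times\U_b$ such that, whenever $\dim V_-(e)=b$:
$$
|x|_H\,\SO(x,\phi^H)=\eta\bigl(R(x,e)\disc V_-(e)\bigr)\,|x|_G\,\Orb^e(x,\phi).
$$
\item[(E2)] On any inner form, if $\Orb^e(x,\phi)=0$ for all $x$ and all $e\ne\pm1$, then the same holds for the Fourier transform of $\phi$.
\item[(E3)] Let $E$ be a finite extension of $F_v^+$, for $v$ prime to $S$, with residue field $\mathbb F_q$ and unramified quadratic extension $E'$. Let $H'\subset H$ be the unramified pair $\U_a\times\U_b\subset\U_{a+b}$ over $E$, or $\GL_a(E')\subset\GL_{2a}(E)$, of rank $\le m$. Let $u\in H'(\scr O_E)$ be regular in $H$, and define $r$ by $q^r=|u|_{H'}/|u|_H$. Then the $\kappa$-orbital integral of $1_{H(\scr O_E)}$ at $u$ equals $(-q)^r\,\SO(u,1_{H'(\scr O_E)})$. Here, $\kappa$ is $\kappa_{(1,-1)}$ in the first case and $(-1)^{\val\det}$ in the second.
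\end{enumerate}
For (E1) and (E2), see \cite{Wal97} and \cite[\S3]{Xia}; at split places they follow by taking constant terms. For (E3), see \cite{LN} with \cite{Wal06}, and \cite{Wal91}.
\end{void}

\begin{void}
A test function $f$ on $G_v$ \emph{matches} a genuine test function $\tilde f$ on $\wt G_v$ if for all $\delta$:
\begin{equation}\label{match}
|\delta|_G\,\SO(\delta,f)=\Delta_v(\delta)\,|\delta^2|_G\sum_{\delta'}\Orb(\tilde\delta'^2,\tilde f),
\end{equation}
where $\delta'$ runs over the conjugacy classes in the stable class of $\delta$.
\end{void}

\begin{prop}\label{transfer}
Let $v\nmid p$ be a finite place.
\begin{enumerate}
\item Every $\tilde f$ supported over a sufficiently small neighborhood of $1$ has a matching function.
\item If $v$ is prime to $S$, the units of the spherical Hecke algebras match.
\item If $w\mid v$ is good and $t$ is strictly dominant, $\mu_w(\det t)^{m-1}\Theta_t$ matches $\wt\Theta_t$.
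\end{enumerate}
\end{prop}
\begin{proof}
(1) For $x$ with small eigenvalues, let $\wt\exp(x)$ be the square of a lift of $\exp(x/2)$. This lift is conjugation-equivariant. Put $\phi:=\tilde f\circ\wt\exp$.

If $\delta^2=\exp(x)$, then $\delta=s\exp(x/2)$ for an involution $s$ commuting with $x$. We have $[s,\exp(x/2)]=[s,\exp(x/4)]^2=1$, so $\tilde\delta^2=\tilde s^2\,\wt\exp(x)$. By Lemmas \ref{invol} and \ref{factor}(3), the right-hand side of \eqref{match} is a constant multiple of the right-hand side of (E1) for $e=s$, the constant depending only on $b$.

Since $G$ is quasi-split, $H$ is the centralizer of an involution $s_b\in G_v$. Two elements $s_b\exp(x/2)$, with $x\in\mathfrak h$ small, are (stably) conjugate in $G_v$ exactly when they are so in $H$. Harish-Chandra descent at $s_b$ therefore turns $\phi^H$ into a function which satisfies \eqref{match} on these stable classes and has vanishing orbital integrals elsewhere. We take the sum over $0\le b\le m$.

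(2) Both sides vanish unless the eigenvalues of $\delta$ are units. In that case, its stable class meets $K_v$, so we may assume $\delta\in K_v$. Let $\delta=su$ be the topological Jordan decomposition. Let $H'\subset H$ be the centralizers of $s$ and $s^2$.

An element of $K_v$ stably conjugate to $s$ or $s^2$ is $K_v$-conjugate to it \cite[Proposition 7.1]{Kot}. Moreover, $u$ generates a pro-odd group, over which the cover splits uniquely. Hence \eqref{match} becomes:
$$
|u|_{H'}\,\SO(u,1_{K_v\cap H'})=\Delta_v(\delta)\,|u|_H\sum_{s'u'}\int1_{K_v\cap H}(h^{-1}u'h)\,\chi(h^{-1}s'h)\,dh.
$$
Here, $s'u'$ runs over the stable class of $\delta$ in $H$, the integral is over $H$ modulo the centralizer, and $\chi(s'):=\tilde s'^2/\tilde s^2\in\{\pm1\}$.

Decompose $H$ into blocks, according to the simple factors of the algebra with involution $F_v[s^2]$. Commutators between distinct blocks depend only on determinants, which are stable invariants. Thus $\chi$ is a product over the blocks. So is $\Delta_v$, by Lemma \ref{factor}(4). Consider one block, defined over an unramified extension $E$ of $F_v^+$. There are three cases.
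\begin{enumerate}
\item[(a)] $H'$ is a Levi subgroup of $H$. Then every $s'$ is conjugate to $s$, and $\chi(h^{-1}sh)=[h,s^2]$. This character of $h$ is trivial on $H'$, on $K_v\cap H$, and on unipotent elements, so it is trivial. No root outside $H'$ is Galois conjugate to its negative, so $\Delta_v=1$. The identity is parabolic descent.
\item[(b)] $H=\GL_{2a}(E)$ and $H'=\GL_a(E')$. Then $s^2$ is a nonsquare unit of $E$, and \eqref{comm2} gives $\chi(h^{-1}sh)=(\det h,s^2)_E=(-1)^{\val\det h}$.
\item[(c)] $H=\U_{a+b}$ and $H'=\U_a\times\U_b$. Then $s=\lambda e$ for a central element $\lambda$ and an involution $e$. The commutator $[\lambda,e']$ depends only on $\det e'$, so $\chi(\lambda e')=\tilde e'^2/\tilde e^2$. This is $\kappa_e$, by Lemma \ref{invol}.
\end{enumerate}
In cases (b) and (c), roots $\pm\beta$ outside $H'$ are conjugate over $L'$ if and only if the residue degree $f(L'/E)$ is odd. Since $r=\sum_{L'}f(L'/E)\val_{L'}(z)$, we find $\Delta_v=(-1)^r$. The identity is (E3).

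(3) These are elementary functions in the sense of \cite{Lab90}. Let $T$ be the diagonal torus. Conjugation gives a bijection $\Iw/T(\scr O)\times tT(\scr O)\to\Iw\,t\,\Iw$. Hence $|\delta|_G\Orb(\delta,\Theta_t)$ equals $1$ on conjugates of $tT(\scr O)$ and $0$ elsewhere, for $T(\scr O)$ of volume $1$. Likewise, $|\delta^2|_G\Orb(\delta^*,\wt\Theta_t)=1$ for $\delta\in tT(\scr O)$, and no other class of $\delta$ contributes. We conclude by Lemma \ref{factor}(2).
\end{proof}

\section{Definite unitary groups}\label{sec-definite}

We now attach Galois representations to genuine forms on definite unitary groups. The hypotheses are tailored to the output of \S\ref{sec-shimura}: no cover at $p$ is given.

\begin{void}\label{datum}
Let $I$ be the unitary group of a central simple $F$-algebra of degree $m$ with a positive involution. Suppose that away from $p$ and $\infty$, this algebra with involution is ad\`elically identified with the one defining $G$. In particular, $I(F^+)\subset G^p$.

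Put $J:=\prod_{v\mid p}I(F_v^+)$. Let $J^0\subset J$ be the open subgroup on which the reduced norm is a unit. By weak approximation, $I(F^+)$ is dense in $J$.

Suppose given an open pro-$p$ subgroup $U_0\subset J$ and a splitting $\sigma:I(F^+)\cap U_0\to\wt G^p$. We assume that for each $h\in I(F^+)\cap J^0$:
\begin{equation}\label{star}
\tilde h\,\sigma(\gamma)\,\tilde h^{-1}=\sigma(h\gamma h^{-1})\quad\text{for all $\gamma$ sufficiently close to $1$ in $J$.}
\end{equation}
\end{void}

\begin{thm}\label{definite}
For any level $K$, every eigensystem in $\scr C(\sigma(I(F^+)\cap U_0)\backslash\wt G^p/K)$ is attached to a representation $\Gal(\bar F/F)\to\GL_m(k)$.
\end{thm}

\begin{void}\label{galois-input}
We shall reduce to the following known statement. Let $\pi$ be an automorphic representation of $I$, unramified outside $S$. Then there is a continuous representation $r(\pi):\Gal(\bar F/F)\to\GL_m(\overline{\mathbb Q}_p)$, unramified at good $w$, such that the eigenvalues of $\Frob_w$ are $q_w^{(m-1)/2}$ times the Satake parameter of $\pi_w$.

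This combines \cite{CH} with base change to $\GL_m$. For the latter, see \cite[Corollaire 5.3]{Lab11} when $F^+\ne\mathbb Q$, and \cite{Shi} in general. The twisted weighted fundamental lemma, assumed in \cite{Shi}, is supplied by \cite{HD}.
\end{void}

\subsection{The places above $p$}

\begin{void}
If $\delta\in J$ and $\delta^2$ is conjugate into $U_0$, we write $\delta=su$, where $u$ is the square root of $\delta^2$ in the pro-$p$ group it generates. Then $s$ is an involution. Note that for inert $v\mid p$, the factor $J_v$ is the unitary group of a Hermitian space.
\end{void}

\begin{lem}\label{atp}
There is a $\{\pm1\}$-valued function $\varphi$ on the involutions of $J$ such that:
\begin{enumerate}
\item $\sigma(\delta^2)=\varphi(s)\,\tilde\delta^2$ in $\wt G^p$, for $\delta\in I(F^+)$ with $\delta^2\in U_0$;
\item $\varphi(s')/\varphi(s)=\prod_{v\mid p\ \mathrm{inert}}\eta_v(\disc V_-(s'_v)/\disc V_-(s_v))$, for stably conjugate $s,s'$.
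\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{star}, the preimage of $I(F^+)\cap J^0$ in $\wt G^p$ is a topological group in which the subgroups $\sigma(I(F^+)\cap U)$, for $U\subset U_0$ open, form a basis at $1$. Its completion is a double cover $\wt J^0$ of $J^0$, split over $U_0$ by $\sigma$. We put $\varphi(s):=\tilde s^2$, computed in $\wt J^0$. Statement (1) follows from $[s,u]=1$.

Fix an inert place $v\mid p$ and let $J_v^1\subset J_v$ be the special unitary group. We claim that $\wt J^0$ is nontrivial over $J_v^1$. Since $m\ge4$, the group $J^1_v$ contains the torus $\diag(a,\bar a/a,\bar a^{-1})$ of a quasi-split $\SU_3$. On this torus, the pairing \eqref{comm} is $(a,\bar a')_{F_v}$ by \eqref{comm2}. Choose elements $x_v,y_v$ on which it equals $-1$.

By weak approximation, we may assume after conjugation that $x_v,y_v$ lie in a maximal $F^+$-torus $T\subset I$. The variety $T$ is rational. We may therefore choose $x,y\in T(F^+)$ close to $x_v,y_v$ at $v$ and close to $1$ at the other places above $p$. Their commutator in $\wt J^0$ is their commutator in $\wt G^p$. The product of \eqref{comm} over all places is $1$ by global reciprocity, and the real places do not contribute, since compact tori are divisible. Hence this commutator is $-1$. The claim follows by continuity.

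The group $J_v^1$ is perfect and has a unique nontrivial double cover \cite{PR}. So $\wt J^0$ agrees with the standard cover over $J_v^1$, and automorphisms of $J^1_v$ have at most one lift to it.

Now $\varphi$ is invariant under $J$-conjugation, since $J$ is generated by $J^0$ and the centralizer of any involution. For (2), it remains to treat $s,s'$ which differ only at $v$ and are not conjugate. Choose anisotropic lines in $V_+(s_v)$ and $V_-(s_v)$ of different discriminants. Let $z\in J_v^1$ act by $-1$ on their sum and by $1$ on its complement. Then $s'$ is conjugate to $sz$, and $\varphi(sz)/\varphi(s)=\tilde z^2[s,z]$. By the previous paragraph, this sign may be computed in the standard cover of $J_v$. It equals $-1$ by Lemma \ref{invol}.
\end{proof}

\begin{lem}\label{type}
For each $v\mid p$, there are arbitrarily small compact open subgroups $U_v\subset J_v$ with characters $\theta_v:U_v\to\mu_p$ such that $\Orb^e(\gamma,\theta_v^a1_{U_v})=0$ for all regular $\gamma$, all $e\ne\pm1$, and all $a$ prime to $p$.
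\end{lem}
\begin{proof}
Let $\Omega\subset\operatorname{Lie}J_v$ be the open set of regular elements which commute with no involution other than $\pm1$. It is nonempty. At a split place, take a generator of a maximal subfield. At an inert place, take $\sqrt D$ times a generator of a totally ramified extension of $F_v^+$ of degree $m$; this element occurs in both Hermitian spaces.

Choose $x_0\in\Omega$ and a $\mathbb Z_p$-lattice $\Lambda=\mathbb Z_px_0\oplus\Lambda'$, with $\Lambda'$ so small that $x_0+p\Lambda\subset\Omega$. Let $\Lambda^\vee$ be its dual for the $\mathbb Q_p$-valued trace form, and let $\psi$ be a character of $\mathbb Q_p$ with kernel $\mathbb Z_p$. For large $j$, the Campbell--Hausdorff formula shows that $U_v:=\exp(p^j\Lambda^\vee)$ is a group and that:
$$
\theta_v(\exp x):=\psi(p^{-j-1}\langle x_0,x\rangle)
$$
is a character. The function $(\theta_v^a1_{U_v})\circ\exp$ is the Fourier transform of a function supported on $ap^{-j-1}(x_0+p\Lambda)\subset\Omega$. We conclude by (E2).
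\end{proof}

\subsection{Comparison of trace formulas}

\begin{void}
Choose $U=\prod U_v\subset U_0$ and $\theta=\prod\theta_v$ as in Lemma \ref{type}, with $U$ torsion-free and small enough for Lemma \ref{factor}(3). Put $\Gamma:=I(F^+)\cap U$. Let $\scr A$ be the space of smooth genuine functions $\phi:\wt G^p\to\mathbb C$ satisfying $\phi(\sigma(\gamma)g)=\theta(\gamma)\phi(g)$ for $\gamma\in\Gamma$. We give $U$ and $I(F^+\otimes\mathbb R)$ volume $1$.

Let $\tilde f=\bigotimes\tilde f_v$ be a genuine test function on $\wt G^p$, with matching functions $f_v$, almost all given by Proposition \ref{transfer}(2). Assume that at one place, the pair is given by Proposition \ref{transfer}(3).

We complete $\bigotimes f_v$ to a function $f$ on $I(\mathbb A_{F^+})$. At real places, we take the polynomial of Lemma \ref{factor}(1). At $p$, we take:
$$
f_p(su):=\Delta_p(s)\,\varphi(s)\,\theta(u)^2
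$$
for central involutions $s$ and $u\in U$, and $f_p:=0$ elsewhere. Here, $\Delta_p(s)$ is the constant value of $\prod_{v\mid p}\Delta_v$ on $sU$.
\end{void}

\begin{prop}\label{trace}
We have $2\tr(\tilde f\mid\scr A)=\sum_\pi m(\pi)\tr\pi(f)$, where $\pi$ runs over the automorphic representations of $I$ and $m(\pi)$ is its multiplicity.
\end{prop}
\begin{proof}
The trace on the left is:
$$
\int_{\Gamma\backslash G^p}\sum_{\gamma\in\Gamma}\theta(\gamma)\tilde f(g^{-1}\sigma(\gamma)g)\,dg.
$$
Only regular $\gamma$ contribute. Let $T$ be the centralizer of such an element. Then $E:=F[\gamma]$ is a product of CM fields, say $r$ in number.

If the orbital integral of $\sigma(\gamma)$ is nonzero, then $[\gamma,T(F_v^+)]=1$ for all finite $v\nmid p$. At a good place $w$, \eqref{comm2} shows that $\gamma\det\gamma$ is a square in $E_w$. Taking norms and using that $m$ is even, we see that $\det\gamma$, hence $\gamma$, is a square in $E_w$. By Chebotarev's theorem, $\gamma=\delta^2$ for some $\delta\in E$. Since $\delta\bar\delta$ is totally positive with square $1$, we have $\delta\in T(F^+)$.

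The group $T(F^+)[2]$ has order $2^r$. By Langlands' theory of obstructions \cite[\S\S6, 9]{Kot}, an ad\`elic class $\delta'$ in the stable class of $\delta$ is rational if and only if $\prod_v\kappa_e(\delta'_v)=1$ for all $e\in T(F^+)[2]$. It then contains a unique rational class.

By Lemma \ref{atp}(1), the $I(F^+)$-conjugates of $\gamma$ in $\Gamma$ contribute $\tau\,\varphi(s)\Orb(\delta^2,\theta1_U)\Orb(\tilde\delta^2,\tilde f)$, where $\tau$ is the volume of $T(F^+)\backslash T(\mathbb A_{F^+})$. By Lemma \ref{atp}(2), the stable class of $\gamma$ therefore contributes:
\begin{equation}\label{contribution}
2^{-r}\tau\sum_{e\in T(F^+)[2]}\varphi(s)\,\Orb^{es}(\delta^2,\theta1_U)\prod_{v\nmid p\infty}\sum_{\delta'_v}\kappa_e(\delta'_v)\,\Orb(\tilde\delta_v'^2,\tilde f_v).
\end{equation}

By Lemma \ref{type}, the term indexed by $e$ vanishes unless $es$ is central in $J$. If there is such an $e$, we may replace the square root $\delta$ by $e\delta$ and so assume that $s$ is central. This determines $\delta$ up to sign, and only the terms $e=\pm1$ remain. By \eqref{match}, the definition of $f$, and the product formulas for $\Delta_v$ and $|\cdot|_G$, we see that \eqref{contribution} equals $2^{1-r}\tau\,\SO(\delta,f)$. This holds for both $\delta$ and $-\delta$, which are not stably conjugate.

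In the trace formula for $f$, only elements $\delta$ with $\delta^2$ regular and $s$ central contribute. Lemma \ref{type}, applied to $\theta^2$, shows in the same way that each of their stable classes contributes $2^{1-r}\tau\,\SO(\delta,f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{definite}]
We may replace $U_0$ by $U$, and shrink $K$ at $S$ so that it is a product and Proposition \ref{transfer}(1) applies to its unit elements.

The group $\Gamma$ acts freely on $G^p/K$, and $\theta$ is trivial modulo the maximal ideal of $\overline{\mathbb Z}_p$. Hence $\scr C(\sigma(\Gamma)\backslash\wt G^p/K)$ is the reduction of a Hecke-stable lattice in $\scr A^K$. By the Deligne--Serre lemma, our eigensystem lifts to $\scr A^K$. Let $\alpha(w)$ be the Satake parameters of the lift.

Let $S_1$ be a finite nonempty set of good places, no two of them conjugate. Apply Proposition \ref{trace} to strictly dominant $\wt\Theta_t$ at $S_1$ and to the unit of $K$ elsewhere. By \S\ref{iwahori}, every irreducible constituent of the corresponding Iwahori--Hecke module cut out of $\scr A$ comes from $\bigotimes_{w\in S_1}\pi_w\otimes(\mu_w^{m-1}\circ\det)$, for some $\pi$ contributing to the right-hand side.

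One of these constituents is spherical with parameters $\alpha(w)$. Thus there is a $\pi$, unramified outside $S$ and not annihilated by the components of $f$ at $S$ and $\infty$, such that $\pi_w\otimes(\mu_w^{m-1}\circ\det)$ has parameter $\alpha(w)$ for $w\in S_1$. These components of $f$ do not depend on $S_1$, and they leave only finitely many possibilities for $\pi$. Hence a single $\pi$ works for all good places.

The Hecke character $\mu|\cdot|^{1/2}$ is algebraic. The semisimplified reduction of $r(\pi)\otimes(\mu|\cdot|^{1/2})^{m-1}$ is the desired representation.
\end{proof}

\section{Half-integral weight}\label{sec-shimura}

In this section, we construct the line bundle $\scr L$ and deduce Theorem \ref{B} from Theorem \ref{definite}.

\subsection{The line bundle $\scr L$}

\begin{void}
For neat $K\subset G^p$, consider the moduli scheme over $W(k)$ of abelian schemes up to prime-to-$p$ isogeny, with an $\scr O_F$-action of signature $(n,n)$ at all places, a prime-to-$p$ polarization, and an isometric level-$K$ structure. (We fix a trivialization of the prime-to-$p$ roots of unity.) It is a union of components of a PEL moduli scheme, of relative dimension $d:=n^2[F^+:\mathbb Q]$.

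It has smooth projective toroidal compactifications \cite{Lan13}. We denote their special fibers by $X=X_{K,\Sigma}$, the boundary by $\partial$, and the map to the minimal compactification by $\pi:X\to X^{\min}$.

The Hodge bundle is locally free of rank $n$ over $\scr O_F\otimes\scr O_X$. An \emph{automorphic vector bundle} is the bundle associated to it by an algebraic representation of $(\Res_{\scr O_F/\mathbb Z}\GL_n)_k$. The determinant $\omega$ of the Hodge bundle descends to an ample line bundle on $X^{\min}$, and the canonical bundle of $X$ is $\omega^n(-\partial)$.
\end{void}

\begin{void}
For a suitable CM type, let $\lambda$ be the determinant of the corresponding half of the Hodge bundle. For $K$ sufficiently small at $S$, we construct a square root $\scr L$ of $\lambda$, together with a genuine action of $\wt G^p$ on the tower of pairs $(X_{K,\Sigma},\scr L)$ lifting the action on $\lambda$.
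\end{void}

\begin{proof}[Construction]
Over $\mathbb C$, the open variety is $G(F^+)\backslash\scr D\times G(\mathbb A_{F^+,f})/K_pK$, where $\scr D$ is the symmetric space and $K_p$ is hyperspecial.

At each real place, the cover of $\SU(n+1,n)$ is the connected double cover. Its restriction to $\U(n)\times\U(n)$ is obtained by extracting a square root of the determinant of the negative definite factor. These square roots define a homogeneous holomorphic line bundle on $\scr D$, with genuine action, whose square induces $\lambda$ for one choice of CM type. The cover splits over $G(F^+)$ and over $K_p$. We thus obtain $\scr L$, with its $\wt G^p$-action, on the open complex tower.

The monodromy obstructing the extension of this square root across the boundary has order at most $2$. Doubling a principal congruence level has ramification index $2$ along every boundary divisor, and so removes it. The Hecke isomorphisms extend by normality.

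Finally, square roots of $\lambda$ are trivializations of a $\mu_2$-gerbe. By smooth and proper base change, their groupoid over $W(k)$ is equivalent to their groupoid over the geometric generic fiber. Hence $\scr L$ and the Hecke isomorphisms extend uniquely over $W(k)$.
\end{proof}

\begin{void}\label{hecke-action}
Let $\scr F$ be a system of coherent sheaves on the $X_{K,\Sigma}$, with compatible pullback maps defining a genuine $\wt G^p$-action. Take global sections of their \'etale Godement resolutions and pass to the colimit over $(K,\Sigma)$. This gives a complex $C(\scr F)$ of smooth $\wt G^p$-representations, exact in $\scr F$. Thus $H^*(K,C(\scr F))$ is a Hecke module, and short exact sequences induce Hecke-equivariant long exact sequences.

If the members of $\scr F$ are the derived pullbacks of one sheaf on $X_{K,\Sigma}$, then:
$$
H^*(K,C(\scr F))=H^*(X_{K,\Sigma},\scr F).
$$
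Indeed, for normal $K'\subset K$ and $K$-admissible $\Sigma'$, the transition map is a toric subdivision followed by a quotient by $K/K'$. The former has derived direct image $\scr O$, and the latter has inertia groups of order prime to $p$. The claim follows from the projection formula. This defines the Hecke action in Theorem \ref{B}.
\end{void}

\subsection{Vanishing}

\begin{void}\label{charts}
We recall the structure of the completion of $X$ along the fiber of $\pi$ over a closed boundary point \cite[\S\S4--7]{Lan16}. It is a quotient $\mathfrak X/\Gamma$ by a free action of an arithmetic group. Here, $\mathfrak X$ is the completion of a torus embedding over $C$, an abelian scheme torsor over a complete local ring. Moreover:
\begin{enumerate}
\item the derived direct image of $\scr O(-\partial)$ along $\mathfrak X\to C$ is a product $\prod_\ell\Psi(\ell)$ of ample line bundles, whose index set is permuted freely by $\Gamma$;
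\item on $\mathfrak X$, automorphic vector bundles are pullbacks of successive extensions of trivial bundles on $C$.
\end{enumerate}

The reduced fiber $\mathfrak T$ of $\mathfrak X\to C$ is the union of the strata indexed by cones in the interior of the cone of positive Hermitian forms. Their closures are smooth proper toric varieties, as are their nonempty intersections, and the nerve is contractible. By Mayer--Vietoris, $R\Gamma(\mathfrak T,\scr O)=k$, and $\mu_2$-torsors on $\mathfrak X$ descend uniquely to $C$.
\end{void}

\begin{lem}\label{vanish}
Let $\scr E=\scr V\otimes\scr L$. Then $H^i(X,\scr E\otimes\omega^a)=0$ for $i<d$ and $a\ll0$.
\end{lem}
\begin{proof}
By Serre duality and Serre vanishing on $X^{\min}$, it suffices to prove $R^i\pi_*(\scr E^\vee(-\partial))=0$ for $i>0$. We check this on formal fibers.

The bundle $\lambda$ is trivial on $\mathfrak X$. Hence $\scr L$ descends to a $2$-torsion line bundle on $C$, compatibly with $\Gamma$. Its tensor product with $\Psi(\ell)$ is ample, so it has no higher cohomology on $C$. By \S\ref{charts}, $R\Gamma(\mathfrak X,\scr E^\vee(-\partial))$ is therefore a coinduced $\Gamma$-module placed in degree $0$. Such a module has no higher $\Gamma$-cohomology.
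\end{proof}

\subsection{Supersingular points}

\begin{void}\label{hasse}
We use generalized Hasse invariants in the following form \cite{Box}, \cite{GK}. There are closed subschemes $X=Z_0\supset\dots\supset Z_d$ and sections $h_j\in H^0(Z_j,\omega^{a_j})$, with $a_j>0$ and $j<d$, such that:
\begin{enumerate}
\item $h_j$ is a nonzerodivisor with zero scheme $Z_{j+1}$;
\item $Z_j$ is supported on the closure of the union of the Ekedahl--Oort strata of codimension $j$ in $X\smallsetminus\partial$;
\item these data are compatible with pullback along all maps in the tower, including the action of $G^p$.
\end{enumerate}
In particular, $Z_d$ is supported on finitely many supersingular points.
\end{void}

\begin{lem}\label{descend}
Every eigensystem in $H^*(X,\scr E)$ occurs in $H^0(Z_d,\scr E\otimes\omega^a)$ for some $a\in\mathbb Z$.
\end{lem}
\begin{proof}
Let $\mathfrak m$ be its maximal ideal. Take the largest $j$ such that $H^i(Z_j,\scr E\otimes\omega^a)_{\mathfrak m}\ne0$ for some $i$ and $a$, and suppose $j<d$. Then multiplication by $h_j$ is bijective on localized cohomology. So the same nonvanishing holds for all $a$ in a residue class mod $a_j$.

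By Lemma \ref{vanish} and induction on $j$, these groups vanish for $i<d-j$ and $a\ll0$. They vanish for $i=d-j$ and $a\gg0$ by Serre vanishing, since the fibers of $\pi$ on $Z_j$ have dimension $<d-j$ by \S\ref{hasse}(2). This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Lemma \ref{descend} and filter $\scr O_{Z_d}$ by powers of its nilradical. The eigensystem then occurs in the sections of one graded piece over the $G^p$-orbit of a supersingular point $x$ of the tower.

Let $I$ be the group of self-quasi-isogenies of the abelian variety at $x$ which respect the $\scr O_F$-action and the polarization. The level structure makes it a group as in \S\ref{datum}. A small open pro-$p$ subgroup $U_0\subset J$ preserves the $p$-divisible group and acts trivially on its Dieudonn\'e module mod $p$.

Hence $I(F^+)\cap U_0$ fixes $x$ and acts trivially on the fibers at $x$ of all automorphic vector bundles, including $\lambda$ and the cotangent bundle. Each of its elements $\gamma$ has a unique lift $\sigma_x(\gamma)\in\wt G^p$ acting trivially on $\scr L_x$. Our sections embed Hecke-equivariantly into a finite sum of copies of:
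$$
\scr C(\sigma_x(I(F^+)\cap U_0)\backslash\wt G^p/K).
$$
In order to apply Theorem \ref{definite}, it remains to verify \eqref{star}.

Let $\scr M$ be the reduced Rapoport--Zink space of $x$, parametrizing quasi-isogenies which preserve the polarization. The uniformization map from $\scr M$ to the tower intertwines the actions of $I(F^+)$ through $J$ and through $G^p$ \cite{RZ}. The pullback of $\scr L$ is thus equivariant under the preimage of $I(F^+)$ in $\wt G^p$. Every $y\in\scr M(k)$ defines a splitting $\sigma_y$ near $1$ as above, and:
$$
\tilde h\,\sigma_y(\gamma)\,\tilde h^{-1}=\sigma_{hy}(h\gamma h^{-1}).
$$

Suppose that $y,y'$ lie on a connected reduced subscheme of $\scr M$ of finite type. An open subgroup of $J$ acts trivially on this subscheme and on the restriction of $\lambda$ to it. Lifts of its rational elements act on $\scr L$ by a constant sign, so $\sigma_y=\sigma_{y'}$ near $1$.

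The isocrystal is basic and the Hodge cocharacter is noncentral in each simple factor. By \cite[Theorem 1.1]{CKV} and the remarks following it, the connected components of $\scr M$ are separated by the Kottwitz homomorphism. This homomorphism vanishes on $J^0$. Thus $x$ and $hx$ lie in the same component for $h\in J^0$, which proves \eqref{star}.
\end{proof}

\section{The boundary}\label{sec-boundary}

We deduce Theorem \ref{A} in three steps. We first locate the cohomology of the Siegel Levi subgroup in $X$. Then we compare its cover with $\wt\GL_n$. Finally, we extract an $n$-dimensional summand from the resulting Galois representation.

\subsection{Zero-dimensional cusps}

\begin{void}
Let $M^pN^p\subset G^p$ be the Siegel parabolic, so $M^p=\GL_n(\mathbb A_{F,f}^p)$. Let $\wt M^p\subset\wt G^p$ be the preimage of $M^p$. The group $N^p$ has a unique lift, which consists of squares. Put:
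$$
\Gamma_0:=\GL_n(\scr O_{F,(p)}),\qquad\Gamma_1:=\ker(\Gamma_0\to\GL_n(\scr O_F/p)).
$$
From now on, $K$ is a sufficiently small principal congruence level, and $K_M:=K\cap M^p$.
\end{void}

\begin{prop}\label{boundary}
There is a genuine $k^\times$-valued character $\nu$ of the preimage of $\Gamma_0$ in $\wt M^p$, whose square factors through the determinant mod $p$, with the following property. Lift $\Gamma_1$ into the kernel of $\nu$. If an eigensystem with parameters $\alpha(w)$ occurs in $H^*(\Gamma_1,\scr C(\wt M^p/K_M))$, then the eigensystem of $G$ with parameters:
\begin{equation}\label{induced}
q_w^n\,\alpha(w)\sqcup q_w^{-n}\,\alpha(\bar w)^{-1}
\end{equation}
occurs in $H^*(X_{K,\Sigma},\scr V\otimes\scr L)$ for some automorphic vector bundle $\scr V$.
\end{prop}
\begin{proof}
Let $Y\subset X$ be the reduced preimage of the zero-dimensional cusps. Over $Y$, the semiabelian scheme is a torus. Let $Y'\to Y$ be the $\Gamma_0$-torsor of bases of its character group tensored with $\mathbb Z_{(p)}$.

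The cusps are indexed by $\Gamma_0N^p\backslash G^p/K$, and the base $C$ of \S\ref{charts} is a point. Thus $Y'$ is a disjoint union of schemes $\mathfrak T$, indexed by $N^p\backslash G^p/K$. The Hodge bundle is trivialized on $Y'$, and $\scr L$ is trivial on each component.

In the limit over $K$, the sections of $\scr L$ on the neutral component form a line. The lift of $N^p$ acts trivially on this line, since it consists of squares and acts trivially on $\lambda$. The preimage of $\Gamma_0$, acting diagonally, defines the character $\nu$. Its square is the character by which $\Gamma_0$ acts on $\lambda$.

Put $\scr C_K:=\scr C(N^p\backslash\wt G^p/K)$, with $\Gamma_0$ acting by left translation twisted by $\nu$. Let $\scr E=\scr V\otimes\scr L$, where $\scr V$ is associated to a representation $V$. Then $R\Gamma(Y',\scr E)=V\otimes\scr C_K$, and therefore:
\begin{equation}\label{betti}
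H^*(Y,\scr E)=H^*(\Gamma_0,V\otimes\scr C_K).
\end{equation}
The underlying quasi-isomorphisms are compatible with the tower. The $\Gamma_0$-cochains of $V\otimes\scr C_{K'}$ are $K/K'$-acyclic, because the stabilizers come from $N^p$ and have order prime to $p$. Hence \eqref{betti} also computes the Hecke module $H^*(K,C(\scr E|_Y))$ of \S\ref{hecke-action}. In particular, restriction from $H^*(X,\scr E)$ to \eqref{betti} is Hecke-equivariant.

We claim that restriction becomes surjective after twisting by $\omega^a$, for large $a$ divisible by $p-1$. Such a twist does not change \eqref{betti}. The torsor $Y'$ and the trivializations of the Hodge bundle and of $\scr L$ extend to the completion of $X$ along $Y$, by the rigidity of tori and of \'etale covers. So every class in \eqref{betti} extends to this completion. By the theorem on formal functions, $R^i\pi_*\scr E\to R^i\pi_*(\scr E|_Y)$ is surjective. The claim follows from Serre vanishing.

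The functions supported on the preimage of $M^pN^pK$ form a direct summand $\scr C(\wt M^p/K_M)$ of $\scr C_K$. The Hecke operators of $G$ act on it through the unnormalized constant term. Since the modulus character takes the value $q_w^{-2n}$ on $e_1(\varpi^2)$, the parameters $\alpha$ give rise to \eqref{induced}.

Finally, Shapiro's lemma shows that an eigensystem in $H^*(\Gamma_1,\scr C_K)$ occurs in $H^*(\Gamma_0,V\otimes\scr C_K)$ for an irreducible $k$-representation $V$ of $\GL_n(\scr O_F/p)$. By Steinberg's restriction theorem, $V$ extends to an algebraic representation.
\end{proof}

\subsection{Changing the cover}

\begin{void}
The cover $\wt M^p$ is not the standard cover of $\GL_n$ over $F$: its factors at $w$ and $\bar w$ do not commute. The following lemma shows that the difference only twists Satake parameters by a character.
\end{void}

\begin{lem}\label{twist}
Suppose that an eigensystem with parameters $\alpha(w)$ occurs in $H^*_{\rm gen}$ at some level. After enlarging $S$, there is a $k^\times$-valued ray class character $\xi_0$ of $F$ such that $\xi_0(w)\alpha(w)$ occurs in $H^*(\Gamma_1,\scr C(\wt M^p/K_M))$ for some $K$.
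\end{lem}
\begin{proof}
Write $\wt M^p_{\rm std}$ for the standard cover. By the Hochschild--Serre spectral sequence, we may shrink the level. We may then enlarge it at $p$ to the first congruence subgroup, since finite-dimensional smooth $k$-representations of a pro-$p$ group are successive extensions of trivial ones. By weak approximation, $\alpha$ thus occurs in $H^*(\Gamma_1,\scr C(\wt M_{\rm std}^p/K_M))$.

Both covers are nontrivial on each $\SL_n(F_w)$. This follows from \eqref{comm2} if $n\ge3$, and by restriction from $n=3$ if $n=2$. They are therefore uniquely isomorphic over $\SL_n$ \cite{PR}. Their Baer difference is then the pullback along $\det$ of a double cover $\wt{\mathbb I}$ of $\mathbb I:=(\mathbb A_{F,f}^p)^\times$. By \eqref{comm2}, its commutator is:
\begin{equation}\label{comm3}
[x,y]=(x,y)_F\,(\Nm x,\Nm y)_{F^+}.
\end{equation}

The two splittings of $\Gamma_1$ agree on $\Gamma_1\cap\SL_n$. Indeed, their ratio extends via $\nu$ to a quadratic character of $\SL_n(\scr O_{F,(p)})$, and this group is generated by elementary matrices, which are squares. For small $K$, the two splittings of $K_M$ also agree on $K_M\cap\SL_n$. We obtain splittings of $\wt{\mathbb I}$ over $O:=\det\Gamma_1$ and $W:=\det K_M$.

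By Chevalley's theorem \cite{Che}, we may enlarge $S$ and shrink $K$ so that each element of $O\cap W$ is the square of an element of the previous $O\cap W$. The two lifts of such an element then coincide and are central.

The Hecke operators have square determinant. They thus preserve the decomposition of cohomology indexed by the finite set $O\backslash\mathbb I/\mathbb I^2W$. Choose $c\in\mathbb I$ whose summand contains our eigensystem. The preimage of $\mathbb I^2W$ is abelian. By the previous paragraph, it has a genuine character $\xi$ which is trivial on $W$ and on $\tilde c^{-1}(O\cap\mathbb I^2W)\tilde c$. Put:
$$
\Xi(\gamma\,\tilde c\,\tilde z):=\xi(\tilde z),\quad\gamma\in O,\ z\in\mathbb I^2W.
$$
Multiplication by $\Xi\circ\det$ identifies the $c$-summands for the two covers. It multiplies the Satake parameter at $w$ by $\xi(\tilde\varpi_w^2)$.

It remains to identify these scalars. Let $\gamma_F$ and $\gamma_{F^+}$ be the products of local Weil indices for the standard additive characters, normalized by $\gamma(1)=1$. They take values in $\mu_4\subset k^\times$ and satisfy $\gamma(xy)=\gamma(x)\gamma(y)(x,y)$. By \eqref{comm3}:
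$$
\xi_0(x):=\xi(\tilde x^2)\,\gamma_F(x)\,\gamma_{F^+}(\Nm x)^{-1}
$$
is a character of $\mathbb I$, with open kernel. It is trivial on $O$ by Weil's product formula, because elements of $O$ are local squares at $p$ and $\infty$. Hence $\xi_0$ is a ray class character. At a good place the two Weil indices cancel, so $\xi_0(\varpi_w)=\xi(\tilde\varpi_w^2)$.
\end{proof}

\subsection{Separating the summands}

\begin{proof}[Proof of Theorem \ref{A}]
We twist by characters, as in \cite{HLTT} and \cite{Sch15}. By Lemma \ref{twist}, we may assume that $\alpha$ occurs in $H^*(\Gamma_1,\scr C(\wt M^p/K_M))$. Put $A_w:=q_w^n\alpha(w)$ and $B_w:=q_w^{-n}\alpha(\bar w)^{-1}$. It suffices to find a representation with Frobenius eigenvalues $A_w$.

Let $\chi$ be a $k^\times$-valued Dirichlet character of odd order and conductor prime to $S$, viewed as a character of $\Gal(\bar F/F)$. Multiplication by $\chi^{1/2}\circ\det$ changes $\alpha(w)$ into $\chi(w)\alpha(w)$. By Proposition \ref{boundary} and Theorem \ref{B}, there is a semisimple representation $R_\chi$ with Frobenius eigenvalues:
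\begin{equation}\label{eigen}
\chi(w)A_w\sqcup\chi(w)^{-1}B_w
\end{equation}
at the good places prime to the conductor of $\chi$.

Fix a prime $\ell$ larger than $p$, $[F:\mathbb Q]$, and the order of the image of $R_1$. Take $\chi$ of order $\ell$. Let $\scr G$ be the image of $(R_\chi,\chi)$ and let $\scr G_0\subset\scr G$ be the kernel of $\chi$.

The representations $R_\chi$ and $R_1$ are semisimple on $\ker\chi$, and they have the same characteristic polynomials there. Hence they are isomorphic on $\ker\chi$, and $|\scr G_0|<\ell$. An element $g\in\scr G$ of order $\ell$ must then centralize $\scr G_0$, so $\scr G=\scr G_0\times\langle g\rangle$.

The elements of $A_w$ and $B_w$ have order prime to $\ell$. By \eqref{eigen} and Chebotarev's theorem, $g$ therefore has eigenvalues $\chi(g)$ and $\chi(g)^{-1}$, each $n$ times. Its eigenspaces give a decomposition:
$$
R_\chi=\chi\rho_\chi\oplus\chi^{-1}\rho'_\chi,
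$$
where $\rho_\chi$ and $\rho'_\chi$ factor through $\scr G_0$. Comparing the prime-to-$\ell$ parts of eigenvalues gives $\rho_\chi\oplus\rho_\chi'\cong R_1$. Comparing their $\ell$-parts shows that $\rho_\chi(\Frob_w)$ has eigenvalues $A_w$ whenever $\chi$ is unramified at $w$ and $\chi(w)\ne1$.

Let $\chi'$ be another character of order $\ell$. Since the image of $R_1$ has order prime to $\ell$, each of its elements is the Frobenius of a good place $w$ with $\chi(w)\ne1$ and $\chi'(w)\ne1$. Hence $\rho_\chi$ does not depend on $\chi$.

Finally, let $w$ be any good place. As $q_w$ is not an $\ell$th power in $\mathbb Q$, there is a $\chi$ as above, unramified at $w$, with $\chi(w)\ne1$. Thus $\rho_\chi$ is unramified at $w$, and $\Frob_w$ has eigenvalues $A_w$.
\end{proof}

\end{document}
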